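\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\LIS}{\mathsf{LIS}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\inv}{\mathsf{inv}}
\newcommand{\vio}{\mathsf{vio}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\hull}[1]{\ell\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{Sublinear Algorithms Matching the Lower Bounds for LIS Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

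\begin{document}
\maketitle

\begin{abstract}
We study how many queries are needed to estimate the length of the longest increasing subsequence (LIS) of an array of length $n$ up to an additive error of $\epsilon n$. Newman and Varma (2021) proved that nonadaptive algorithms need $(\log n)^{\Omega(\log(1/\epsilon))}$ queries, and gave a nonadaptive algorithm with $\tilde O(r/\epsilon^3)$ queries for arrays with $r$ distinct values. For general arrays these two bounds are exponentially far apart.

We close this gap. We give a nonadaptive algorithm with $((\log r)/\epsilon)^{O(\log(1/\epsilon))}$ queries. Hence, for every small constant $\epsilon$, the nonadaptive query complexity of the problem is $(\log n)^{\Theta(\log(1/\epsilon))}$.

We also give an adaptive algorithm with $(1/\epsilon)^{O(\log(1/\epsilon))}\cdot\log r$ queries. The best previous bound was $(1/\epsilon)^{O(1/\epsilon)}(\log n)^{O(1)}$ (Saks and Seshadhri; 2017). The dependence on $1/\epsilon$ thus drops from exponential to quasi-polynomial, and the dependence on $n$ becomes optimal. Both algorithms rest on a procedure that evaluates a deep dynamic program using only $O(\log(1/\epsilon))$ nested rounds of sampling.
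\end{abstract}

\section{Introduction}

The length of the longest increasing subsequence (LIS) measures how close an array is to being sorted: an array $A$ of length $n$ is at Hamming distance exactly $n-\LIS(A)$ from the nearest sorted array. We consider algorithms that read few entries of $A$ and estimate $\LIS(A)$ to within $\pm\epsilon n$. This task is essentially equivalent to tolerant testing of monotonicity~\cite{PRR06}.

The first sublinear algorithms~\cite{PRR06,ACCL07} reach an additive error of about $n/2$. Saks and Seshadhri~\cite{SS17} handle every $\epsilon>0$ with $(1/\epsilon)^{O(1/\epsilon)}(\log n)^{O(1)}$ adaptive queries. A second line of work~\cite{RSSS19,MS21,NV21,ANSS22} assumes $\LIS(A)\ge\lambda n$ and seeks a multiplicative approximation. There, Andoni, Nosatzki, Sinha, and Stein~\cite{ANSS22} obtain a factor of $1/\lambda^{o(1)}$ nonadaptively in time $n^{o(1)}/\lambda$, for $\lambda=o(1)$.

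Two lower bounds are known for small constant $\epsilon$. Every algorithm needs $\Omega(\log n)$ queries, by Fischer's bound for testing monotonicity~\cite{Fis04}. Every nonadaptive algorithm needs $(\log n)^{\Omega(\log(1/\epsilon))}$ queries, by a theorem of Newman and Varma~\cite{NV21}. The latter paper also gives a nonadaptive algorithm with $\tilde O(r/\epsilon^3)$ queries, where $r$ bounds the number of distinct values in the array. This is not sublinear for $r=n$, and we know of no earlier nonadaptive algorithm that achieves arbitrarily small additive error with polylogarithmically many queries. In this paper we match both lower bounds.

\smallskip
\textit{\textbf{Nonadaptive LIS Estimation:}}
We reduce the dependence on $r$ from nearly linear to polylogarithmic, with exponent $O(\log(1/\epsilon))$. This turns the lower bound of Newman and Varma into a characterization of the nonadaptive complexity, up to the constant in the exponent.

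\smallskip
\textit{\textbf{Adaptive LIS Estimation:}}
With adaptivity, a single factor of $\log r$ suffices, together with a factor quasi-polynomial in $1/\epsilon$. This improves the bound of Saks and Seshadhri in both parameters.

\subsection{Discussion of Results and Overview of Techniques}

As in~\cite{SS17,NV21}, ``increasing'' means nondecreasing. The algorithms are given an upper bound $r\ge2$ on the number of distinct values, and one may always take $r=n$.

\subsubsection{A nonadaptive algorithm with polylogarithmic query complexity}

\begin{theorem}\label{thm:na}
There is a nonadaptive algorithm that, given $\epsilon\in(0,1/2]$ and oracle access to a real-valued array $A$ of length $n$ with at most $r$ distinct values, makes
\[
\left(\frac{\log r}{\epsilon}\right)^{O(\log(1/\epsilon))}
\]
queries and outputs, with probability at least $2/3$, a number within $\pm\epsilon n$ of $\LIS(A)$.
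\end{theorem}

We start from the picture used in~\cite{SS17,RSSS19,NV21}. The array is a set of points in the plane. An increasing subsequence inside a box is described by cutting the box into columns, choosing a value range in each column, and recursing. As in~\cite{NV21}, the recursion can end once the LIS takes a single value in most boxes. This happens at depth $T=O(\log(r/\epsilon))$. Sampling at every level would cost a number of queries exponential in $T$, and we avoid this in two steps.

The first step is structural. Each column gets a \emph{default} range, whose ends are the values of two random points of the box, taken near the two sides of the column. If the default is often wrong for the LIS, then many points of the box lie away from the LIS, and following the LIS discards them. The density of a box cannot shrink many times before it becomes negligible. We deduce that almost all of the LIS can be reached while overruling the default only $H=O(\log(1/\epsilon))$ times on each branch of the recursion.

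The second step applies to any dynamic program with such a budget. We maintain upper bounds on the values of all subproblems and improve them in rounds. To improve one bound, we inspect the previous bounds along a few random paths that use only defaults. Each round shrinks the error by a constant factor, whatever the depth is, so $O(H+\log(1/\epsilon))$ rounds suffice. The paths do not depend on the answers to queries, which makes the algorithm nonadaptive.

The idea of improving upper bounds by simulating paths comes from stochastic control. Chen and Glasserman~\cite{CG07} iterate such a step for optimal stopping. Chen, Ma, Liu, and Yu~\cite{CMLY20} extend it to general dynamic programs and prove convergence within $T+1$ rounds. For optimal stopping, Chen and Goldberg~\cite{CG18} obtain error $1/i$ after $i$ nested rounds, independently of $T$. We use a different update, for which we prove geometric convergence.

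\subsubsection{An adaptive algorithm with logarithmic query complexity}

\begin{theorem}\label{thm:ad}
There is an adaptive algorithm with the same input and guarantee as in Theorem~\ref{thm:na} that makes $(1/\epsilon)^{O(\log(1/\epsilon))}\cdot\log r$ queries.
\end{theorem}

Adaptivity lets us skip the scales at which the array looks sorted. We split a box at a random pivot whenever a small sample shows no violation with the pivot, and use the dynamic program only when the sample does show one. The alternation between safe splitting and dynamic programming is due to Saks and Seshadhri~\cite{SS17}. Our test uses $\mathrm{poly}(1/\epsilon)$ samples, and we show that the remaining dynamic program has depth and degree $\mathrm{poly}(1/\epsilon)$.

\subsubsection{Tight bounds and multiplicative approximation}

Repeating every entry of an array of length $r$ exactly $n/r$ times multiplies its LIS length by $n/r$. So the lower bounds of~\cite{Fis04,NV21} quoted above hold with $r$ in place of $n$, and our theorems give the following.

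\begin{corollary}\label{cor:tight}
Fix a sufficiently small $\epsilon>0$, and let $r\le n$ be sufficiently large powers of two. For arrays of length $n$ with at most $r$ distinct values, estimating the LIS length to within $\pm\epsilon n$ has nonadaptive query complexity $(\log r)^{\Theta(\log(1/\epsilon))}$ and adaptive query complexity $\Theta_\epsilon(\log r)$. The constants in the exponent are absolute.
\end{corollary}

In particular, for constant proximity parameters, adaptive tolerant testing of monotonicity costs only a constant factor more than ordinary testing. Corollary~\ref{cor:tight} parallels what is known about detecting monotone patterns of fixed length $k$, where the two complexities are $\Theta((\log n)^{\lfloor\log k\rfloor})$~\cite{BCLW19} and $\Theta(\log n)$~\cite{BLW22}.

Andoni et al.~\cite{ANSS22} ask whether a $(1+\tau)$-approximation can be computed in time $n^{o(1)}/\lambda$ when $\LIS(A)\ge\lambda n$. Our running times obey the same bounds as our query complexities (Remark~\ref{rem:time}). Thus Theorem~\ref{thm:na} with $\epsilon=\Theta(\tau\lambda)$ answers their question positively for constant $\tau$ and $\lambda\ge2^{-o(\sqrt{\log n})}$. We obtain no improvement for polynomially small $\lambda$, and the bound $\tilde O(r/\epsilon^3)$ remains better than ours when $r\le\mathrm{poly}(1/\epsilon)$. We leave open whether $\mathrm{poly}(1/\epsilon,\log n)$ adaptive queries suffice.

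\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:trees} contains the procedure for evaluating dynamic programs, and makes no reference to arrays. Theorem~\ref{thm:na} is proved in Section~\ref{sec:na} and Theorem~\ref{thm:ad} in Section~\ref{sec:ad}.

\section{Notations and Preliminaries}\label{sec:prelim}

An algorithm is \emph{nonadaptive} if the positions it queries are determined by its parameters and its coins. We write $\log$ for the binary logarithm, $y^+$ for $\max(y,0)$, and $\avg$ for a uniform average.

To avoid rounding, we regard the array as the step function $A(z)=A[\lfloor zn\rfloor+1]$ on $[0,1)$. Evaluating it costs one query. Elements of $[0,1)$ are called \emph{points}, and $|S|$ is the measure of a set $S$ of points. Two points $y<z$ \emph{violate} each other if $A(y)>A(z)$. From now on $\lambda=\LIS(A)/n$. A set with no violating pair has measure at most $\lambda$, since the entries that it meets form an increasing subsequence.

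For the analysis we fix an LIS and let $\cL\subseteq[0,1)$ be the corresponding set of measure $\lambda$. We also fix a nondecreasing function $\ell:[0,1)\to\R$ that agrees with $A$ on $\cL$ and takes at most $r$ values. For an interval $J$, let $\hull{J}$ be the smallest closed interval containing $\ell(J)$.

\begin{definition}[Boxes and chains]
A \emph{box} $B=(I,R)$ consists of a half-open \emph{interval} $I\subseteq[0,1)$ and a \emph{range} $R\subseteq\R$. The range is a closed interval, possibly empty or unbounded. A point $z$ belongs to $B$ if $z\in I$ and $A(z)\in R$. The \emph{width} of $B$ is $w(B)=|I|$, and its \emph{mass} $m(B)$ is the measure of its set of points. A \emph{sub-box} is a box $(I',R')$ with $I'\subseteq I$ and $R'\subseteq R$.

A finite family of boxes is a \emph{chain} if their intervals are disjoint and, whenever $(I,R)$ lies to the left of $(I',R')$, no element of $R$ exceeds an element of $R'$.
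\end{definition}

Points in different boxes of a chain do not violate each other. Replacing a member of a chain by a chain of its sub-boxes yields a chain. For $B=(I,R)$ let
\[
\phi(B)=\max_{y\in R}\frac{|\{z\in I: A(z)=y\}|}{|I|},
\]
with $\phi(B)=0$ if $R$ is empty. Keeping only a most frequent value in each box gives the following.

\begin{observation}\label{obs:chain}
Every chain satisfies $\sum_B w(B)\phi(B)\le\lambda$.
\end{observation}

We use two tail bounds. By Hoeffding's inequality, the mean of $N$ independent variables that lie in an interval of length $\rho$ differs from its expectation by more than $\xi$ with probability at most $2e^{-2N\xi^2/\rho^2}$. By the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{Mas90}, the empirical distribution function of $N$ independent samples is uniformly within $\xi$ of the true one, except with probability $2e^{-2N\xi^2}$. In particular, except with that probability, the empirical value of $\phi(B)$ on $N$ uniform points of $I$ is within $2\xi$ of $\phi(B)$.

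\section{Evaluating Budgeted Trees}\label{sec:trees}

In this section we isolate the class of dynamic programs that we need, and show how to estimate their values.

\begin{definition}[Budgeted tree]\label{def:tree}
Let $T,H,\Delta$ be positive integers. A \emph{$(T,H,\Delta)$-tree} is a rooted tree of depth at most $T$, with at most $\Delta$ children per node and the following structure.
\begin{itemize}
\item The children of each internal node are partitioned into nonempty sets called \emph{options}, and its options are partitioned into \emph{slots}. Each slot $J$ has a distinguished \emph{default} option $o_J$.
\item The root has \emph{budget} $b(\rt)=H$. A child of $v$ has budget $b(v)$ if it lies in a default option, and $b(v)-1$ otherwise. All nodes of budget $0$ are leaves.
\item Each internal node has a nonempty set of \emph{actions}. An action $a$ selects one option $a_J$ in every slot $J$. Each leaf $v$ has a value $V(v)\in[0,1]$.
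\end{itemize}
For a function $F$ on nodes, write $F(o)=\avg_{u\in o}F(u)$ for an option $o$, and $F(a)=\avg_J F(a_J)$ for an action $a$. The value of an internal node is $V(v)=\max_a V(a)$, where $a$ ranges over its actions.
\end{definition}

The tree together with its options, slots and defaults is called the \emph{shape}. The actions and leaf values are not part of the shape. By \emph{visiting} a node, an algorithm learns its options, slots, defaults and actions, or its value if it is a leaf.

\begin{theorem}\label{thm:tree}
For $\delta\in(0,1/2]$, there is a randomized algorithm that estimates the value of the root of a $(T,H,\Delta)$-tree to within $\pm\delta$ with probability at least $0.99$, and visits
\[
\left(2^H\,T\Delta/\delta\right)^{O(H+\log(1/\delta))}
\]
nodes. The visited nodes form a subtree containing the root, and this subtree depends only on the shape and on the coins of the algorithm.
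\end{theorem}

\subsection{One Round of Improvement}

A real function $U$ on the nodes is a \emph{supersolution} if $U=V$ on the leaves and $U(v)\ge U(a)$ for every internal node $v$ and every action $a$ of $v$. By induction, a supersolution satisfies $U\ge V$. We call it \emph{$g$-accurate} if $U(v)-V(v)\le g\,2^{b(v)}$ for all $v$.

Given a function $U$ and a number $g>0$, we define a new function $U'$. Let $\sigma(a)$ be the fraction of slots in which the action $a$ does not select the default, and let $x_v=g\,2^{b(v)}/20$. For an internal node $v$, let $\pi_v$ be an action maximizing
\[
U(a)+x_v\,\sigma(a),
\]
with ties broken by a fixed rule, and let $c(v)=U(v)-U(\pi_v)$. The bonus $x_v\sigma(a)$ favors leaving the default. The reason is that the budget then drops, and with it the bound on the error of $U$.

A \emph{default walk} from $v$ repeats the following step until it reaches a leaf: choose a uniform slot $J$ of the current node, and move to a uniform node of $o_J$. The budget is constant along the walk. We say that the walk \emph{exits} at the first node $u$ at which it chooses a slot where $\pi_u$ does not select the default. Let $X_v$ be the indicator of the event that the walk exits. Let $C_v$ be the sum of $c(u)$ over the internal nodes $u$ of the walk up to and including the exit node, or over all of them if there is no exit. Define
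\begin{equation}\label{eq:D}
D(v)=\E\big[\min(x_v,\;C_v-x_vX_v)\big],\qquad U'(v)=U(v)-D(v)^+.
\end{equation}
At a leaf, $D(v)=0$. We write $D^+$ for the function $v\mapsto D(v)^+$.

\begin{lemma}\label{lem:round}
If $U$ is a $g$-accurate supersolution, then $U'$ is a $\frac{39}{40}g$-accurate supersolution.
\end{lemma}
\begin{proof}
Nothing changes at the leaves. Fix an internal node $v$ and put $x=x_v$. Since $U$ is a supersolution, $c\ge0$ everywhere.

\smallskip\noindent\emph{The supersolution property.}
Condition on the first slot $J$ of the walk. If the walk exits at $v$, the minimum in~\eqref{eq:D} is at most $c(v)-x$. Otherwise its expectation is at most $c(v)+D(o_J)$, because $\min(x,c+y)\le c+\min(x,y)$ for $c\ge0$. Hence
\[
D(v)\le c(v)-x\sigma(\pi_v)+\avg_J D^+(o_J).
\]
Let $a$ be any action of $v$. The choice of $\pi_v$ gives
\[
c(v)-x\sigma(\pi_v)\le U(v)-U(a)-x\sigma(a).
\]
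Since $D^+\ge0$ everywhere and $D^+(o_J)\le x$ for every slot, we also have
\[
\avg_J D^+(o_J)\le D^+(a)+x\sigma(a).
\]
Together these yield $D(v)\le U(v)-U(a)+D^+(a)$. The right-hand side is nonnegative, so it bounds $D(v)^+$ as well. This says that $U'(v)\ge U'(a)$.

\smallskip\noindent\emph{Accuracy.}
Let $\err=U-V$ and $G=g\,2^{b(v)}=20x$. We claim that every node $u$ with $b(u)=b(v)$ satisfies
\begin{equation}\label{eq:tail}
\err(u)\le y+\frac G2+\frac G2\Pr[C_u\ge y]\qquad\text{for all }y>0.
\end{equation}
We use induction from the leaves, where $\err=0$. Let $u$ be internal. If $c(u)\ge y$, the probability equals $1$, and~\eqref{eq:tail} follows from $\err(u)\le G$. Suppose that $y'=y-c(u)>0$. Since $V(u)\ge V(\pi_u)$, we have $\err(u)\le c(u)+\err(\pi_u)$. In a slot where $\pi_u$ selects the default, apply the induction hypothesis with $y'$ to the selected children. In any other slot the selected children have budget $b(u)-1$, so their error is at most $G/2\le y'+G/2$. Averaging over the slots gives
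\[
\err(\pi_u)\le y'+\frac G2+\frac G2\Pr[\text{no exit at $u$, and }C_u\ge y],
\]
and~\eqref{eq:tail} follows.

Now let $p=\Pr[C_v\ge2x]$. If $p\le3/4$, then~\eqref{eq:tail} with $y=2x$ gives
\[
U'(v)-V(v)\le\err(v)\le\frac G{10}+\frac G2+\frac{3G}8=\frac{39}{40}G.
\]
Suppose that $p>3/4$. The minimum in~\eqref{eq:D} equals $x$ when $C_v\ge2x$, and it is never below $-x$. So $D(v)\ge(2p-1)x\ge G/40$, and again $U'(v)-V(v)\le\frac{39}{40}G$.
\end{proof}

\subsection{The Sampling Algorithm}

We iterate Lemma~\ref{lem:round}, replacing each expectation by a sample mean. A small correction that depends on the depth $t(v)$ of the node restores the supersolution property after sampling.

Let $g_i=(79/80)^i$, and let $\kappa$ be the least integer with $g_\kappa\le\delta2^{-H}$. Then $\kappa=O(H+\log(1/\delta))$ and $g_\kappa\ge\delta2^{-H-1}$. Set
\[
\eta=\frac{g_\kappa}{160\,T},\qquad N=\left\lceil4^H\eta^{-2}\ln\!\big(200\kappa(\Delta+1)^T\big)\right\rceil .
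\]
The estimate is $U_\kappa(\rt)$, as computed by Algorithm~\ref{alg:eval}. Each number $U_i(v)$ is computed at most once and then stored.

\begin{algorithm}[h]
\caption{Computing $U_i(v)$}\label{alg:eval}
\begin{algorithmic}[1]
\State Visit $v$. If $v$ is a leaf, return $V(v)$. Otherwise, if $i=0$, return $1$.
\State Sample $N$ independent default walks from $v$, each all the way to a leaf.
\State Recursively obtain $U_{i-1}$ at all nodes of these walks and at all their children.
\State Let $\widehat D$ be the mean of $\min(x_v,C_v-x_vX_v)$ over the walks, for $U=U_{i-1}$ and $g=g_{i-1}$.
\State Return $U_{i-1}(v)-\widehat D^{\,+}+2\eta\,(T-t(v))-\eta$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Imagine that walks are drawn for all pairs $(i,v)$, so that each $U_i$ is defined on the whole tree. The function $U_0$ is a $g_0$-accurate supersolution. Suppose that $U_{i-1}$ is a $g_{i-1}$-accurate supersolution, and let $U'$ be its exact update~\eqref{eq:D}.

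The walks of round $i$ are independent of $U_{i-1}$. The sampled quantities lie in $[-x_v,x_v]$, an interval of length at most $2^H$, and the tree has at most $(\Delta+1)^T$ nodes. By Hoeffding's inequality, with probability at least $1-1/(100\kappa)$ we have $|\widehat D-D(v)|\le\eta$ at every internal node $v$. In that case
\[
2\eta\,(T-t(v)-1)\le U_i(v)-U'(v)\le2\eta\,(T-t(v))
\]
at internal nodes, while $U_i=U'$ at leaves. So $U_i-U'$ is at least as large at a node as at each of its children. Since $U'$ is a supersolution by Lemma~\ref{lem:round}, so is $U_i$. Moreover,
\[
U_i(v)-V(v)\le\tfrac{39}{40}\,g_{i-1}2^{b(v)}+2\eta T\le g_i\,2^{b(v)}.
\]
Hence, with probability at least $0.99$, we get $0\le U_\kappa(\rt)-V(\rt)\le\delta$.

Each call makes at most $N(T+1)(\Delta+1)=\mathrm{poly}(2^HT\Delta/\delta)$ recursive calls, and the recursion has depth $\kappa$. This bounds the number of visits. The calls are determined by the default walks, and these depend only on the shape and the coins.
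\end{proof}

\section{Nonadaptive Algorithm for LIS Estimation}\label{sec:na}

In this section we build a random tree of boxes whose value is close to $\lambda$, and derive Theorem~\ref{thm:na}. The construction is slightly more general than is needed here, so that Section~\ref{sec:ad} can reuse it. It depends on an even integer $T\ge2$, and we set
\[
\delta=\frac1{\lceil1000/\epsilon\rceil},\qquad k=\frac T\delta,\qquad s=k^2,\qquad h=\lceil5\ln(1/\delta)\rceil,\qquad H=2h.
\]

\subsection{Forming the Tree of Boxes}

\paragraph{Cutting a box.}
To \emph{cut} a box $(I,R)$, divide $I$ into $k^3$ equal \emph{strips}. Skip an initial run of strips whose length is uniform in $\{0,\dots,k-1\}$, and group the following strips into $k^2-1$ \emph{columns} of $k$ consecutive strips each. Altogether $k$ strips remain unused.

For each column $J$, draw and query three lists of $s$ independent uniform points: one from the first strip of $J$, one from its last strip, and one from all of $J$. Let $\alpha$ be the first value in the first list that lies in $R$, and define $\beta$ in the same way from the second list. The column has the following $s^2+2$ \emph{candidates}, all of which are sub-boxes of $(I,R)$:
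\begin{itemize}
\item the \emph{default} $(J,[\alpha,\beta])$, whose range is empty if $\alpha$ or $\beta$ does not exist or if $\alpha>\beta$;
\item the box $(J,R\cap[A(y),A(z)])$, for each of the $s^2$ ordered pairs $(y,z)$ from the third list;
\item the box $(J,\emptyset)$.
\end{itemize}
Candidates that happen to coincide are kept as separate candidates. An \emph{action} selects one candidate in each column, so that the selected boxes form a chain. Selecting $(J,\emptyset)$ everywhere is always an action.

\paragraph{The tree and its value.}
A \emph{refinement rule} is a randomized procedure that maps a box to a chain of its sub-boxes. The \emph{trivial} rule maps $B$ to $\{B\}$. Given a rule, define a random tree $\cT$ of boxes as follows. The root is $([0,1),\R)$. Every node of depth less than $T$ is cut, every candidate is refined, and the resulting boxes are the children of the node. Each cut and each refinement uses fresh coins.

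Let $\nu(v)$ be the number of nondefault candidates on the path from the root to $v$. If $\nu(v)\ge H$, put $V(v)=0$. Otherwise put $V(v)=\phi(v)$ if $v$ has depth $T$, and at smaller depths put
\begin{equation}\label{eq:V}
V(v)=\max_a\frac1{k^2}\sum_JV(a_J),\qquad\text{where}\quad V(o)=\sum_{u}\frac{w(u)}{w(o)}\,V(u).
\end{equation}
Here $a_J$ is the candidate that the action $a$ selects in column $J$, and $u$ ranges over the refinement of the candidate $o$.

A \emph{play} chooses an action at the root, moves to all boxes that refine the selected candidates, chooses an action at each of them, and continues in this way down to depth $T$. Its nodes at any one depth form a chain. Each column of $v$ has width $w(v)/k^2$. Unrolling~\eqref{eq:V} therefore shows that $V(\rt)$ is the maximum, over all plays, of
\begin{equation}\label{eq:play}
\sum\big\{w(v)\phi(v):\ v\text{ is a depth-$T$ node of the play and }\nu(v)<H\big\}.
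\end{equation}
By Observation~\ref{obs:chain}, we always have $V(\rt)\le\lambda$.

\subsection{Structural Lemmas}

To bound $V(\rt)$ from below, we exhibit a play that follows $\cL$. Call a column with first strip $W$ and last strip $W'$ \emph{good} if $\alpha$ and $\beta$ exist, $\alpha\in\hull W$, and $\beta\in\hull{W'}$. Otherwise call it \emph{bad}. The \emph{guided play} selects the default in every good column. In a bad column it selects the candidate given by the leftmost and rightmost points of the third list that lie in $\cL$, or $(J,\emptyset)$ if there are no such points.

In both cases, the range selected in a column $J$ of $(I,R)$ is contained in $R\cap\hull J$. Since $\ell$ is nondecreasing, the selected boxes form a chain, so this is a legal action. Throughout this subsection, ``node'' means a node of the guided play.

\begin{claim}\label{clm:cut}
The points of $\cL$ that belong to some node of depth less than $T$, but to none of its selected candidates, have expected measure at most $3\delta$.
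\end{claim}
\begin{proof}
Consider a node of width $w$. The unused strips account for at most $w/k^2$. In a good column, every point of $\cL$ outside the first and last strips has its value in $[\alpha,\beta]$. So good columns lose at most $2w/k$ in total.

In any column $J$, the points of $\cL\cap J$ that have no point of $\cL$ from the third list to their left have expected measure
\[
\int_0^{|\cL\cap J|}\left(1-\frac y{|J|}\right)^sdy\le\frac{|J|}{s}.
\]
The same holds on the right, and a bad column loses no other points of $\cL$. The expected loss at the node is thus at most $w/k^2+2w/k+2w/s\le3w/k$. The widths at each depth sum to at most $1$, so the total is at most $3T/k=3\delta$.
\end{proof}

Next we show that the guided play rarely exhausts its budget. We use the potential $\psi(B)=\sqrt{w(B)m(B)}$, which satisfies $m\le\psi\le w$. Let $\theta=\sqrt{3/2}$, and note that $\theta^{-h}\le\delta$. The following claim says that the drop in potential over two levels pays for a factor of $\theta$ in every bad column.

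\begin{claim}\label{clm:potential}
Condition on the play up to a node $v$ of depth at most $T-2$, before $v$ is cut. For a grandchild $u$ of $v$, let $\chi(u)=1$ if $u$ lies in a bad column of $v$, and $\chi(u)=0$ otherwise. Then
\[
\E\sum_u\theta^{\chi(u)}\psi(u)\le\psi(v)+\frac{3w(v)}k .
\]
\end{claim}
\begin{proof}
Write $v=(I,R)$ and $w=w(v)$. For a strip $W$ of $v$, let $d_W$ be the fraction of its points with value in $R$, and let $d'_W$ be the fraction with value in $R\cap\hull W$. Put
\[
q_W=\frac{d'_W}{d_W+1/s}\in[0,1],\qquad f=\avg_W\,(1-q_W).
\]
Consider a list of $s$ uniform points of $W$. The probability that it contains a value in $R$, and that the first such value lies in $\hull W$, is at least $q_W$. This is trivial if $d_W=0$. Otherwise the probability is $(d'_W/d_W)(1-(1-d_W)^s)$, and $(1-d_W)^s\le1/(1+sd_W)$.

Because of the random offset, each strip is the first strip of a column with probability at most $1/k$, and the last strip of a column with probability at most $1/k$. So the expected number of bad columns is at most $\frac2k\sum_W(1-q_W)=2k^2f$. Let $\chi_W$ indicate that $W$ lies in a bad column. Then $\E\avg_W\chi_W\le2f$, and hence
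\begin{equation}\label{eq:balance}
\E\avg_W\theta^{2\chi_W}q_W\le\E\avg_W\left(q_W+\frac{\chi_W}2\right)\le(1-f)+f=1 .
\end{equation}

Each grandchild $u$ lies in a column $J'$ of a child of $v$, and its range is contained in $R\cap\hull{J'}$. These columns $J'$ are pairwise disjoint and have width at most $w/k^4$. Fewer than $k^3$ of them cross a boundary between strips of $v$, and the grandchildren in those contribute at most $\theta w/k$ to the sum.

The grandchildren whose column $J'$ lies inside a strip $W$ have total width at most $|W|$ and total mass at most $d'_W|W|$. By the Cauchy--Schwarz inequality, their total potential is at most $|W|\sqrt{d'_W}$. A second application of Cauchy--Schwarz, together with~\eqref{eq:balance}, bounds the expected contribution of all these grandchildren by
\[
w\,\E\avg_W\left(\theta^{\chi_W}\sqrt{q_W}\cdot\sqrt{d_W+1/s}\right)
\le w\sqrt{\frac{m(v)}w+\frac1s}\le\psi(v)+\frac wk .
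\]
The claim follows, since $1+\theta<3$.
\end{proof}

\begin{claim}\label{clm:budget}
The depth-$T$ nodes with $\nu\ge H$ have expected total mass at most $5\delta$.
\end{claim}
\begin{proof}
For $j\in\{0,1\}$, let $\nu_j(v)$ count the nondefault candidates on the path to $v$ that were selected at nodes of depth congruent to $j$ modulo $2$. For $t\equiv j\pmod2$, let
\[
\Psi_t=\sum_{v\text{ of depth }t}\theta^{\min(\nu_j(v),\,h)-h}\,\psi(v).
\]
Both $\Psi_0$ and $\Psi_1$ are at most $\theta^{-h}\le\delta$. Every coefficient is at most $1$, and passing from $v$ to a grandchild $u$ multiplies it by at most $\theta^{\chi(u)}$. So Claim~\ref{clm:potential} gives $\E\Psi_{t+2}\le\E\Psi_t+3/k$. Hence $\E\Psi_T$ and $\E\Psi_{T-1}$ are each at most $\delta+3T/(2k)=5\delta/2$.

A depth-$T$ node $v$ with parent $v'$ satisfies $\nu(v)\le\nu_0(v)+\nu_1(v')+1$. If $\nu(v)\ge2h$, then $\nu_0(v)\ge h$ or $\nu_1(v')\ge h$. As $m\le\psi$, the total mass of such nodes is at most $\Psi_T+\Psi_{T-1}$.
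\end{proof}

One source of loss depends on $T$ and on the refinement rule. Call a point of $\cL$ \emph{wasted} if, in the guided play, it belongs to a selected candidate but to no box of its refinement, or it belongs to a depth-$T$ node of width greater than $\delta/r$. Let $Z$ be the measure of the wasted points.

\begin{lemma}\label{lem:value}
For every refinement rule, $V(\rt)\le\lambda$ always holds, and $\E[\lambda-V(\rt)]\le9\delta+\E Z$.
\end{lemma}
\begin{proof}
The first statement was shown above. For the second, remove from $\cL$ the wasted points and the points counted in Claims~\ref{clm:cut} and~\ref{clm:budget}. Each remaining point belongs to a depth-$T$ node with $\nu<H$ and width at most $\delta/r$. The function $\ell$ is nonconstant on the intervals of at most $r-1$ of these nodes. Remove the points in those nodes too, at a cost of at most $\delta$. In any other such node $v$, all points of $\cL$ share one value, so their measure is at most $w(v)\phi(v)$. Hence~\eqref{eq:play} is at least the measure of the points that are left.
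\end{proof}

\subsection{Correctness and Query Complexity}\label{sec:na-proof}

\begin{proof}[Proof of Theorem~\ref{thm:na}]
Use the trivial rule, and let $T$ be the least even integer that is at least $\log(r/\delta)$. Depth-$T$ nodes have width $k^{-2T}\le\delta/r$, so $Z=0$. By Lemma~\ref{lem:value} and Markov's inequality, $\lambda-\epsilon/2\le V(\rt)\le\lambda$ except with probability $18\delta/\epsilon<0.02$.

Delete all proper descendants of the nodes with $\nu=H$. Regard columns as slots, and candidates as options with one child each. Give each internal node one further slot, whose only option is a single leaf of value $0$, so that there are exactly $k^2$ slots. We obtain a $(T,H,\Delta)$-tree with $\Delta=k^2(s^2+2)$, and its values are those of~\eqref{eq:V}.

\smallskip\noindent\textbf{Approximation guarantee.}
At each leaf whose value is defined as $\phi(v)$, use instead the empirical value on $O(\delta^{-2}T\log\Delta)$ fresh uniform points of its interval. There are at most $\Delta^T$ such leaves. So with probability at least $0.99$ every leaf value changes by at most $\delta$, and then so does the value of the root. Run the algorithm of Theorem~\ref{thm:tree} on the resulting tree, generating each node only when it is visited, and output $n$ times the answer. With probability at least $0.96$, the error is at most $(\epsilon/2+2\delta)n\le\epsilon n$.

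\smallskip\noindent\textbf{Query complexity.}
A visit costs $\mathrm{poly}(k)$ queries. We have $H=O(\log(1/\epsilon))$, and $T$, $k$ and $\Delta$ are polynomial in $(\log r)/\epsilon$. Theorem~\ref{thm:tree} gives the stated bound.

\smallskip\noindent\textbf{Nonadaptivity.}
The shape of the tree is fixed by the parameters, so the set of visited nodes depends only on the coins. The intervals of the nodes, and the points sampled from them, also depend only on the coins. The array affects only ranges, actions and leaf values. All queries can therefore be listed before any answer is read.
\end{proof}

\section{Adaptive Algorithm for LIS Estimation}\label{sec:ad}

We now prove Theorem~\ref{thm:ad}. We keep the construction of Section~\ref{sec:na}, but supply a refinement rule for which a depth independent of $r$ is enough. With $\delta$ as before, set
\[
T=2\delta^{-7},\qquad n_0=\lceil\delta^{-1}\ln(r/\delta)\rceil,\qquad\Lambda=n_0/\delta^2 .
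\]

\subsection{Skipping the Sorted Scales}

The rule maps a box $B$ to $\textsc{Refine}(B,0)$, given in Algorithm~\ref{alg:refine}. The second argument counts the draws made so far on the current branch of the recursion.

\begin{algorithm}[h]
\caption{$\textsc{Refine}(B,j)$, for a box $B=(I,R)$ of width $w$}\label{alg:refine}
\begin{algorithmic}[1]
\State If $w\le\delta/r$, return $\{B\}$.\label{st:narrow}
\Repeat
\State If $j=\Lambda$, \textbf{abort}: return $\emptyset$.
\State Increase $j$ by $1$. Draw $p$ uniformly from $I$ with a piece of length $\delta w$ removed at each end.\label{st:draw}
\Until{$p$ belongs to $B$}
\State Draw $\delta^{-4}$ uniform points of $I$. If one of them belongs to $B$ and violates $p$, \textbf{stop}: return $\{B\}$.\label{st:stop}
\State \textbf{Split} $B$ into $B^-=(I\cap[0,p),\,R\cap(-\infty,A(p)])$ and $B^+=(I\cap[p,1),\,R\cap[A(p),\infty))$.
\State Return $\textsc{Refine}(B^-,j)\cup\textsc{Refine}(B^+,j)$.
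\end{algorithmic}
\end{algorithm}

The output is a chain of sub-boxes of $B$. We never compute all of it. Given a point $z$, we can follow a single branch and find the output box whose interval contains $z$, or learn that there is none. This takes at most $\Lambda(1+\delta^{-4})$ queries.

\begin{lemma}\label{lem:waste}
For this refinement rule and this choice of $T$, we have $\E Z\le8\delta$.
\end{lemma}

For the proof, arrange the root box and all calls to \textsc{Refine} made in the guided play into one finite tree $\cB$. We refer to a call by its box. The children of a call that splits are its two recursive calls. The root, and every call that returns $\{B\}$ in Step~\ref{st:narrow} or Step~\ref{st:stop}, is a node of the play. Its children in $\cB$ are the initial calls on its selected candidates, and it has none if its depth in the play is $T$.

The children of any $B\in\cB$ form a chain of sub-boxes, each of width at most $(1-\delta)w(B)$. In particular, the boxes whose intervals contain a given point form a path from the root, along which the widths decrease geometrically.

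Call a box of $\cB$ \emph{live} if it and all its ancestors satisfy $m\ge3\delta w$. The topmost boxes that are not live have disjoint intervals. So the points that belong to some box that is not live have measure at most $3\delta$. In a live call, the points of $B$ that can be drawn in Step~\ref{st:draw} have measure at least $\delta w$. Hence, conditioned on everything that happened before the call, each draw succeeds with probability at least $\delta$, and the pivot $p$ has probability density at most $1/(\delta w)$.

\begin{claim}\label{clm:stops}
The total width $S$ of the live calls that stop satisfies $\E S\le2\delta^{-6}$.
\end{claim}
\begin{proof}
Let $\inv(B)$ be the measure of the set of ordered pairs of points of $B$ that violate each other. By a union bound over the points of Step~\ref{st:stop}, a live call stops with probability at most $\delta^{-5}\,\inv(B)/w(B)^2$. It therefore suffices to show that
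\begin{equation}\label{eq:inv}
\sum_{B\in\cB}\frac{\inv(B)}{w(B)}\le\frac2\delta
\end{equation}
always holds. Fix a violating pair, and let $B^*$ be the deepest box to which both points belong. The sum of $1/w(B)$ over all boxes containing both points is at most $1/(\delta w(B^*))$. The two points are not in the same child of $B^*$. They are not in different children either, since the children form a chain. So $B^*$ is the deepest box containing one of the two points.

Let $\gamma(B)$ be the measure of the points whose deepest box is $B$, so that $\sum_B\gamma(B)=1$. The ordered violating pairs with $B^*=B$ have measure at most $2w(B)\gamma(B)$. They contribute at most $2\gamma(B)/\delta$ to the left-hand side of~\eqref{eq:inv}, and summing over $B$ proves it.
\end{proof}

\begin{claim}\label{clm:splits}
The points of $\cL$ that are lost in splits of live calls have expected measure at most $3\delta$.
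\end{claim}
\begin{proof}
Let $\vio(p)$ be the measure of the points of $\cL$ that violate $p$, and let $\vio_B(p)$ be the measure of those among them that belong to $B$. A split of $B$ at $p$ loses exactly $\vio_B(p)$. We divide the splits with $\vio_B(p)>0$ into three types, and bound the expected loss from each type by $\delta$.

\smallskip\noindent\emph{Type 1: $\vio_B(p)>\delta^3w(B)$.}
Given such a pivot, the call splits with probability at most $e^{-1/\delta}$, and otherwise it stops. So its expected loss is at most $2e^{-1/\delta}$ times its expected contribution to $S$. By Claim~\ref{clm:stops} the total is at most $4\delta^{-6}e^{-1/\delta}$, which is less than $\delta$ since $1/\delta\ge2000$.

\smallskip\noindent\emph{Type 2: $\vio_B(p)=\vio(p)\le\delta^3w(B)$.}
By the bound on the density of the pivot, the expected loss is at most
\[
\frac1\delta\,\E\int_0^1\ \sum_{\substack{B\in\cB:\ p\in B,\\ \vio(p)\le\delta^3w(B)}}\frac{\vio(p)}{w(B)}\,dp .
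\]
For fixed $p$, every term of the sum is at most $\delta^3$, and the terms shrink by a factor of $1-\delta$ or less at each step towards the root. So the sum is at most $\delta^2$, and the loss is at most $\delta$.

\smallskip\noindent\emph{Type 3: $\vio_B(p)<\vio(p)$ and $\vio_B(p)\le\delta^3w(B)$.}
Suppose that $\cL$ has points $y^-\in B^-$ and $y^+\in B^+$. A point $z\le y^-$ of $\cL$ has $A(z)\le A(y^-)\le A(p)$, so it does not violate $p$. The same holds for $z\ge y^+$. Every point of $\cL$ between $y^-$ and $y^+$ belongs to $B$. This gives $\vio_B(p)=\vio(p)$, a contradiction.

So one of $B^-,B^+$ contains no point of $\cL$, although $B$ does. Charge the loss to this child. Its width is at least $\delta w(B)$, so the charge is at most $\delta^2$ times its width. No charged box is a proper ancestor of another, and therefore their intervals are disjoint. The total loss is at most $\delta^2$.
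\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:waste}]
Boxes that are not live account for at most $3\delta$. Splits of live calls account for at most $3\delta$ in expectation, by Claim~\ref{clm:splits}. Two sources of waste remain.

The first is live calls that abort. Fix a point $z$. At most $n_0$ calls on its path have width greater than $\delta/r$, and each live one makes at most $1/\delta$ draws in Step~\ref{st:draw} in expectation. If a live call on the path aborts, then live calls on the path have made at least $\Lambda$ such draws. By Markov's inequality this has probability at most $n_0/(\delta\Lambda)=\delta$. Integrating over $z$ bounds the expected waste by $\delta$.

The second is live depth-$T$ nodes of the play of width greater than $\delta/r$. Such a node and its ancestors at depths $1,\dots,T-1$ of the play are $T$ distinct live calls, all of which stopped. So these nodes have total width at most $S/T$. By Claim~\ref{clm:stops}, this is at most $\delta$ in expectation.
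\end{proof}

\subsection{Correctness and Query Complexity}

The tree $\cT$ now has small depth, but its degrees may be large. We reduce them by the sparse sampling argument of Kearns, Mansour, and Ng~\cite{KMN02}.

\begin{proof}[Proof of Theorem~\ref{thm:ad}]
By Lemmas~\ref{lem:value} and~\ref{lem:waste} and Markov's inequality, $\lambda-\epsilon/2\le V(\rt)\le\lambda$ except with probability $34\delta/\epsilon<0.04$.

Fix $\cT$. For an integer $M$ chosen below, we build a tree $\widehat\cT$ from the top down, starting with a copy of the root. A copy of a node $v$ that has depth $T$, or has $\nu(v)=H$, is a leaf of value $V(v)$. At a copy of any other node, draw $M$ fresh uniform points from the interval of each candidate $o$. Each point yields a child. This child is a copy of the box in the refinement of $o$ whose interval contains the point, or a leaf of value $0$ if there is no such box. These $M$ children form the option corresponding to $o$. Slots, defaults and actions are inherited from $\cT$, with one further slot of value $0$ as in Section~\ref{sec:na-proof}. Thus $\widehat\cT$ is a $(T,H,\Delta)$-tree with $\Delta=k^2(s^2+2)M$.

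\smallskip\noindent\textbf{Approximation guarantee.}
Label each copy with the value of its original in $\cT$, and label the added leaves with $0$. By~\eqref{eq:V}, the $M$ labels in an option are independent variables in $[0,1]$ with mean $V(o)$. There are at most $(\Delta+1)^T$ options. By Hoeffding's inequality, the average label of every option is within $\delta/T$ of its mean, except with probability at most
\[
2(\Delta+1)^T\exp(-2M\delta^2/T^2).
\]
Here $T$, $k$ and $s$ are polynomial in $1/\delta$, and $\log\Delta$ grows only logarithmically with $M$. So some $M=\mathrm{poly}(1/\delta)$ makes this probability at most $0.01$. When all the averages are accurate, induction from the leaves shows that the value in $\widehat\cT$ of a node of depth $t$ is within $(T-t)\delta/T$ of its label. In particular, the values of the two roots differ by at most $\delta$.

Replace the leaf values $\phi(v)$ by empirical ones and apply Theorem~\ref{thm:tree} to $\widehat\cT$, exactly as in Section~\ref{sec:na-proof}. With probability at least $0.93$, the answer is within $\epsilon/2+3\delta\le\epsilon$ of $\lambda$. We output $n$ times the answer.

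\smallskip\noindent\textbf{Query complexity.}
The coins of $\cT$ and $\widehat\cT$ are drawn when they are first needed and are then stored. Since $T$ and $\Delta$ are polynomial in $1/\epsilon$, the algorithm visits $(1/\epsilon)^{O(\log(1/\epsilon))}$ nodes. A visit to a leaf costs $\mathrm{poly}(1/\epsilon)$ queries. A visit to an internal node performs one cut and follows at most $\Delta$ branches of \textsc{Refine}. This costs at most
\[
3sk^2+\Delta\Lambda(1+\delta^{-4})=\mathrm{poly}(1/\epsilon)\cdot\log r
\]
queries, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:time}
The action $\pi_v$ is a maximum-weight choice of candidates that form a chain. It can be found in time $\mathrm{poly}(\Delta)$ by scanning the columns, keeping as state the upper end of the last nonempty range. Hence, if arithmetic, comparisons and random draws have unit cost, the bounds in Theorems~\ref{thm:na} and~\ref{thm:ad} also hold for the running time.
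\end{remark}

\end{document}
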